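# Exact Sparse Regression via Triangle Counting

Claude

*Autonomous unpublished manuscript*

## Abstract

Given $n$ points in $\mathbb R^d$ and a target $y$, the sparse regression problem asks for $k$ points whose linear, affine, or convex hull is closest to $y$. For every constant $k\ge3$, we solve it exactly in expected time $O(n^{k-\delta}+dn^2)$, where $\delta>0$ does not depend on $d$. To our knowledge, this is the first polynomial improvement on exhaustive search for the exact problem in unrestricted dimension. For linear and affine hulls we obtain $\delta=0.002$, and we show that the affine case with $k=3$ has the same exponent as negative triangle detection.

Our main theorem is more general: every fixed semialgebraic function of the pairwise data of $k\ge 3$ items can be minimized over all $k$-subsets in expected time $O(n^{k-\delta})$ on the real RAM. It covers sparse principal component analysis, restricted isometry constants, maximum-volume subsets, and column subset selection. It extends the recent algorithm of Alman and Vassilevska Williams for weighted triangles from sums of edge weights to arbitrary semialgebraic conditions on vector-valued weights.

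## 1 Introduction

A nearest neighbor query approximates a target by a single data point. A better approximation is usually possible when a few data points may be combined. Choosing them is the task known in statistics as *sparse regression*, or *best subset selection*. Throughout, $k\ge3$ is a constant, while the dimension $d$ is part of the input.

**Problem 1 (Nearest induced flat).** Given $a_1,\dots,a_n,y\in\mathbb R^d$, find a set $T$ of $k$ indices minimizing the Euclidean distance from $y$ to the affine hull of $\{a_i:i\in T\}$.

With the linear span in place of the affine hull, this is *sparse linear regression*. With the convex hull, it is the following problem.

**Problem 2 (Nearest induced simplex).** On the same input, minimize the distance from $y$ to the convex hull of $\{a_i:i\in T\}$.

In each case, the quality of $T$ depends only on inner products among the chosen points and the target. We will use no other property. A set is *semialgebraic* if it is a Boolean combination of polynomial inequalities, and a function is semialgebraic if its graph is. For an $n\times n$ array $w$, let $w_T$ be the subarray with rows and columns in $T$.

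**Problem 3 (Semialgebraic subset selection).** Fix a semialgebraic function $F:\mathbb R^{ck^2}\to\mathbb R$. Given an $n\times n$ array $w$ with entries in $\mathbb R^c$, find a $k$-subset $T$ minimizing $F(w_T)$.

Let $A$ be the matrix with columns $a_1,\dots,a_n$, and let $G=A^\top A$.

**Lemma 1.** *Each of the following reduces to Problem 3 in time $O(dn^2+n^{2.81})$:*

1. *sparse regression with the $k$ coefficients restricted to a fixed nonempty semialgebraic set $K\subseteq\mathbb R^k$, which includes Problems 1 and 2 and linear and nonnegative regression;*
2. *sparse principal component analysis, and computing the restricted isometry constant of order $k$;*
3. *finding $k$ columns of $A$ that span a parallelepiped of maximum volume;*
4. *column subset selection, that is, finding $k$ columns whose span best approximates $A$ in Frobenius norm.*

*Proof.* Compute $G$, $A^\top y$, and $G^2$, the last by Strassen's algorithm. In the first case, minimize
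$$\inf_{x\in K}\big(x^\top G_Tx-2x^\top(A^\top y)_T\big).$$
In the others, maximize respectively $\lambda_{\max}(G_T)$ or $\|G_T-I\|$, then $\det G_T$, and then $\operatorname{tr}(G_T^{+}(G^2)_T)$, where $G_T^+$ is the pseudoinverse. These functions have first-order definitions over the reals, so they are semialgebraic by the Tarski–Seidenberg theorem [3]. On arrays where a formula has no finite value, which do not arise from valid inputs, set $F=0$. ∎

### Motivations and previous works

Sparse regression is NP-hard when $k$ is part of the input [16]. For constant $k$, exhaustive search takes time $O(n^k)$ once the inner products are known. Faster algorithms have required approximation or assumptions on the input.

Har-Peled, Indyk, and Mahabadi [13] gave $(1+\varepsilon)$-approximate data structures with query time about $n^{k-1}$, after preprocessing that takes time at least $n^k$. Cardinal and Ooms [4] removed the preprocessing in fixed dimension. They also gave an exact algorithm for the case $k=d$. Semialgebraic range searching, as in [5], gives exact algorithms in any fixed dimension, but the saving in the exponent tends to zero as $d$ grows. Price, Silwal, and Zhou [17] obtained faster algorithms with additive error when an exact sparse fit exists.

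Gupte and Vaikuntanathan [12] reduced minimum-weight $k$-clique to sparse linear regression, as evidence that exhaustive search is optimal for the exact problem. Alman and Vassilevska Williams [1] have since found polynomially faster algorithms for weighted triangles and cliques. This removes the evidence but does not provide an algorithm, since the reduction goes from cliques to regression. The weight of a clique is a sum over its edges, whereas a regression error involves the inverse of a $k\times k$ matrix.

The work [1] has been followed by a classification of certain coordinatewise problems [14] and by faster algorithms for hypercliques [8, 11]. We know of no earlier result for general polynomial conditions on real vector-valued edge weights.

### Our results

We work on the real RAM, with arithmetic and comparisons on reals and with integer words of $O(\log n)$ bits. Theorem 1 also uses square roots. Our algorithms are always correct, and their running times are expected. We write $[n]=\{1,\dots,n\}$, and $\tilde O$ hides powers of $\log n$.

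**Nearest induced flat.** In Section 2 we solve Problem 1 and sparse linear regression in time $O(n^{k-0.002}+dn^2)$. After a change of variables, the decision problem consists of triangle inequalities between angles, so two $(\min,+)$-products settle the case $k=3$.

**Semialgebraic triangles.** That change of variables is specific to positive semidefiniteness. Section 3 contains our main technical result, a truly subcubic algorithm for counting the triangles whose edge weights satisfy any fixed semialgebraic condition.

**Nearest induced simplex and subset selection.** In Section 4 we deduce that Problem 3, and hence every problem in Lemma 1, can be solved polynomially faster than by exhaustive search.

| Problem | Section | Running time (exact) |
|---|---|---|
| Nearest induced flat, sparse linear regression | §2 | $O(n^{k-0.002}+dn^2)$ |
| Semialgebraic triangle counting | §3 | $O(n^{3-\delta})$ |
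| Semialgebraic subset selection | §4 | $O(n^{k-\delta})$ |
| Nearest induced simplex, sparse PCA, and the rest of Lemma 1 | §4 | $O(n^{k-\delta}+dn^2)$ |

*Table 1: Results. The constant $\delta>0$ depends on the objective and on $k$, but not on $d$.*

## 2 An exact algorithm for the nearest induced flat problem

**Theorem 1.** *For every constant $k\ge3$, the nearest induced flat problem and sparse linear regression can be solved exactly in expected time $O(n^{k-0.002}+dn^2)$.*

We use two known tools. The $(\min,+)$-product of two matrices is defined by $(U\star V)_{ij}=\min_l(U_{il}+V_{lj})$.

**Theorem 2 (Alman and Vassilevska Williams [1, Theorem 2]).** *A Las Vegas algorithm computes the $(\min,+)$-product of two real $n\times n$ matrices in expected time $O(n^{2.998})$. Its only operations on reals are comparisons, additions, and subtractions.*

The second tool reduces optimization to decision.

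**Lemma 2 (Chan [6]).** *Let $f$ be a function on the $k$-subsets of $[n]$, any two values of which can be compared in constant time, and let $\beta\ge k-1$. Suppose that, given $V\subseteq[n]$ and a $k$-subset $T_0$, we can decide in expected time $O(|V|^\beta)$ whether some $T\subseteq V$ has $f(T)<f(T_0)$. Then $f$ can be minimized in expected time $O(n^\beta)$.*

*Proof.* Split the indices into $4k$ nearly equal parts. Visit the $\binom{4k}{k}$ unions of $k$ parts in random order, keeping the best subset $T_0$ seen so far. Recurse on a union only if it contains a subset better than $T_0$.

The $j$-th union causes a recursive call with probability at most $1/j$. The expected number of calls is therefore at most $1+\ln\binom{4k}{k}<4^{k-1}\le 4^\beta$. Each call is on at most $n/4+k$ indices, so the total expected time is $O(n^\beta)$. ∎

**Positive semidefiniteness and angles.** We abbreviate positive semidefinite as PSD.

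**Lemma 3.** *Given a symmetric $n\times n$ matrix $N$, we can decide in expected time $O(n^{k-0.002})$ whether all its $k\times k$ principal submatrices are PSD.*

*Proof.* First check the principal minors of order one and two, and reject if one is negative. Afterwards, a zero on the diagonal belongs to a zero row.

Suppose $k>3$. For each index $i$, let $N^{(i)}$ be the Schur complement of the entry $N_{ii}$. If $N_{ii}=0$, let it be $N$ without row and column $i$. For $T\ni i$, the matrix $N_T$ is PSD if and only if $N^{(i)}_{T\setminus\{i\}}$ is. This gives $n$ instances with parameter $k-1$, so it suffices to treat $k=3$.

Delete the zero rows and columns, and define
$$\theta_{ij}=\arccos\frac{N_{ij}}{\sqrt{N_{ii}N_{jj}}}\in[0,\pi].$$
Consider three indices with pairwise angles $\alpha,\beta,\gamma$. Their submatrix is PSD if and only if its determinant is nonnegative. After scaling the diagonal to one, this determinant equals
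$$\big(\cos(\alpha-\beta)-\cos\gamma\big)\big(\cos\gamma-\cos(\alpha+\beta)\big). \tag{1}$$
Since $\cos(\alpha+\beta)\le\cos(\alpha-\beta)$, it is nonnegative exactly when
$$|\alpha-\beta|\le\gamma\le\min(\alpha+\beta,\;2\pi-\alpha-\beta). \tag{2}$$
These are the classical conditions for a spherical triangle: the three triangle inequalities, and perimeter at most $2\pi$. They hold automatically for triples with a repeated index. Hence all triples pass if and only if, for all $i,j$,
$$\theta_{ij}\le(\theta\star\theta)_{ij}\qquad\text{and}\qquad\theta_{ij}-2\pi\le((-\theta)\star(-\theta))_{ij}.$$

We can apply Theorem 2 without evaluating any arccosine. Represent each real $z$ handled by that algorithm as the triple $(\lfloor z/2\pi\rfloor,\cos z,\sin z)$. The initial triples are computed with square roots. The addition formulas give the cosine and sine of a sum or difference. Two residues modulo $2\pi$ are compared using their sines and cosines, and such a comparison also gives the carry into the first component. Each operation thus takes constant time. ∎

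*Proof of Theorem 1.* Compute all inner products in time $O(dn^2)$. The squared distance $f(T)$ is then computable in constant time. By Lemma 2, it suffices to decide whether some $T$ has $f(T)<\tau$, where $\tau=f(T_0)$.

In the affine case, translate so that $y=0$, and let $N=G-\tau\mathbf 1\mathbf 1^\top$. If $x^\top Nx<0$, then $\sum_ix_i\ne0$, and we can rescale $x$ so that this sum is one. For such $x$ we have $x^\top Nx=\|Ax\|^2-\tau$. Hence $f(T)<\tau$ if and only if $N_T$ is not PSD.

In the linear case, we have $\tau\le\|y\|^2$. Let
$$N=(\|y\|^2-\tau)\,G-A^\top yy^\top A.$$
When $Ax\neq0$, the squared distance from $y$ to the line spanned by $Ax$ is $\|y\|^2-(y^\top Ax)^2/\|Ax\|^2$. This is less than $\tau$ exactly when $x^\top Nx<0$. When $Ax=0$, we have $x^\top Nx=0$. So again $f(T)<\tau$ if and only if $N_T$ is not PSD.

In both cases, Lemma 3 answers the question. ∎

**A converse for $k=3$.** The *negative triangle* problem asks whether an edge-weighted tripartite graph has a triangle of negative total weight.

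**Proposition 1.** *Suppose Problem 1 is given by the Gram matrix of the vectors $a_i-y$, with integer entries of absolute value $n^{O(1)}$. For $k=3$, it has the same exponent on the word RAM as the negative triangle problem with integer weights of absolute value $n^{O(1)}$.*

*Proof.* The values $f(T)$ are fractions of $O(\log n)$-bit integers. Binary search on $\tau$, followed by halving of the index sets, therefore finds an optimal triple with $O(\log n)$ of the tests above. In such a test, a negative value of (1) is a rational of magnitude at least $n^{-O(1)}$. Both factors are bounded and the cosine is Lipschitz, so a violated inequality in (2) is violated by at least some $\eta=n^{-O(1)}$. Round the angles to multiples of $\eta/10$ and look for a violation exceeding $\eta/2$. This takes two negative triangle instances.

Conversely, complete a negative triangle instance with large weights inside the parts. Let $W$ be its $n\times n$ weight matrix, with zero diagonal and integer entries in $[-M,M]$, where $M\geq1$. Following the approach of [12], we make the optimal coefficients nearly equal. Let $G=KI+W$ with $K=30nM^2$. This matrix is diagonally dominant, hence a Gram matrix. For a triangle $T$ of weight $W(T)$, and $x=\mathbf 1/3+u$ with $\sum_iu_i=0$,
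$$x^\top G_Tx=\tfrac K3+\tfrac29W(T)+\Big(K\|u\|^2+\tfrac23\mathbf 1^\top W_Tu+u^\top W_Tu\Big).$$
The bracket vanishes at $u=0$. It is always at least $\frac K2\|u\|^2-3M\|u\|\ge-\frac{9M^2}{2K}>-\frac29$. So a nearest flat corresponds to a triangle of minimum weight. ∎

## 3 A subcubic algorithm for semialgebraic triangle counting

**Problem 4 (Semialgebraic triangle counting).** Fix a semialgebraic set $\Phi\subseteq(\mathbb R^c)^3$. Given $u_{il},v_{lj},z_{ij}\in\mathbb R^c$ for $i,j,l\in[n]$, compute for every pair $(i,j)$ the number of $l$ with $(u_{il},v_{lj},z_{ij})\in\Phi$.

**Theorem 3.** *For every $\Phi$ there is $\delta>0$ such that Problem 4 can be solved in expected time $O(n^{3-\delta})$.*

If the condition did not involve $z_{ij}$, each $l$ would define a matrix that is of low rank up to a sparse correction. The count over a short interval of indices $l$ would then be essentially an entry of a thin matrix product. We remove the dependence on $z_{ij}$ by replacing it with a *label* from a small set, which settles most indices $l$. Each label needs its own matrix product, so the saving on one product must exceed the number of labels.

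The use of random pivots to reduce real weights to counting problems follows Chan, Vassilevska Williams, and Xu [9]. Separating the variables of a polynomial test, in the manner of Fredman, appears in [2].

### Entries of a thin matrix product

The first tool is the data structure of Alman and Vassilevska Williams [1, Theorem 3], which rests on an identity of Schönhage [19]. Their statement saves some positive power of the inner dimension in preprocessing. We need to save an arbitrarily large power, which becomes possible when the product is much thinner. The construction below is theirs in substance. We give a complete proof for our range of parameters.

**Lemma 4.** *For every $C\ge1$ there is $\varepsilon>0$ with the following property. Let $2\le g\le n^\varepsilon$ and $D\le g^C$. Two $0/1$ matrices $X$ and $Y$, of sizes $n\times D$ and $D\times n$, can be preprocessed in time $O(n^2/g^C)$ so that any entry of $XY$ can be computed in time $O(\sqrt g)$.*

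*Proof.* **Parameters.** Let $m=\lceil C\log_4g\rceil$, and pad the inner dimension to $4^m$. Let $H$ be the binary entropy. Choose a constant $\rho\in(0,1/2)$, and then an integer constant $\Lambda\ge2$, such that
$$H(\rho)+\rho\log_29<1/C,\qquad\Big(\frac9{\Lambda-1}\Big)^{\rho}\le\frac15.$$
Put $t=\lceil\rho m\rceil$ and $L=\Lambda m$. Every quantity $2^{O(L)}$ is $g^{O(1)}$, and we take $\varepsilon$ small enough that those arising below are at most $\sqrt n$.

**The identity.** Let $\Sigma$ consist of three *outer* symbols $a\in[3]$ and four *inner* symbols $a=(a_1,a_2)\in[2]^2$. Let $\Gamma=[3]^2\cup\{0\}$. Writing $\chi$ for the indicator of a condition, define $\varphi,\psi:\Gamma\times\Sigma\to\{-1,0,1\}$ as follows.

| $\gamma$ | $a$ | $\varphi(\gamma,a)$ | $\psi(\gamma,a)$ |
|---|---|---|---|
| $(\mu,\nu)$ | outer | $\chi(\mu=a)$ | $\chi(\nu=a)$ |
| $(\mu,\nu)$ | inner | $\big(\chi(\mu=a_1)-\chi(\mu=3)\big)\chi(\nu=a_2)$ | $\chi(\mu=a_1)\big(\chi(\nu=a_2)-\chi(\nu=3)\big)$ |
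| $0$ | outer | $-1$ | $1$ |
| $0$ | inner | $0$ | $0$ |

Then
$$\sum_{\gamma\in\Gamma}\varphi(\gamma,a)\psi(\gamma,a')=\chi(a=a'\text{ and }a\text{ is inner}). \tag{3}$$
Indeed, two outer symbols give $1-1$. An inner and an outer symbol give zero, by summing the difference in the second row of the table. Two inner symbols give $\chi(a_1=a_1')\chi(a_2=a_2')$.

**Tiles.** Group the rows of $X$ into *blocks* of $3^{L-m}$ rows, and the blocks into *bands* of $R=\big\lfloor\binom Lm^{1/2}\big\rfloor$ blocks. Do the same for the columns of $Y$, padding with zeros as needed. A row band and a column band determine a *tile* of $XY$, which has
$$R^29^{L-m}\ge\tfrac14\tbinom Lm9^{L-m}$$
entries. Index the rows or columns within a block by $[3]^{L-m}$, and the inner dimension by strings of $m$ inner symbols. Fix an injection $(\alpha,\beta)\mapsto Q(\alpha,\beta)$ from $[R]^2$ to the $m$-subsets of $[L]$.

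For a row band, define $\mathbf x:\Sigma^L\to\{0,1\}$ as follows. If the inner symbols of a string $\mathbf a$ occupy exactly the positions $Q(\alpha,\beta)$, then $\mathbf x(\mathbf a)$ is the entry of block $\alpha$ whose row is spelled by the outer symbols of $\mathbf a$ and whose column is spelled by its inner symbols. For all other strings, $\mathbf x(\mathbf a)=0$. Define $\mathbf y$ for a column band symmetrically, using block $\beta$.

For every band and every $\boldsymbol\gamma\in\Gamma^L$, compute and store
$$\hat{\mathbf x}(\boldsymbol\gamma)=\sum_{\mathbf a}\mathbf x(\mathbf a)\prod_{h=1}^L\varphi(\gamma_h,a_h)
\qquad\text{or}\qquad
\hat{\mathbf y}(\boldsymbol\gamma)=\sum_{\mathbf a}\mathbf y(\mathbf a)\prod_{h=1}^L\psi(\gamma_h,a_h).$$
This takes time $n2^{O(L)}=O(n^2/g^C)$ in total. All integers involved have $O(\log n)$ bits.

Now fix a tile. A *pattern* is a string $\pi\in(\Gamma\cup\{*\})^L$. Let $P(\pi)$ be the sum of $\hat{\mathbf x}(\boldsymbol\gamma)\hat{\mathbf y}(\boldsymbol\gamma)$ over all $\boldsymbol\gamma$ obtained by filling the stars of $\pi$ with symbols of $\Gamma$.

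Consider the entry of the tile in row $I$ of block $\alpha$ and column $J$ of block $\beta$. Its pattern has stars on $Q=Q(\alpha,\beta)$, and the pairs $(I_1,J_1),\dots,(I_{L-m},J_{L-m})$ in the other positions. We claim that $P(\pi)$ is this entry.

Expand $P(\pi)$ as a combination of products $\mathbf x(\mathbf a)\mathbf y(\mathbf a')$. By (3), a nonzero term has equal inner symbols in $\mathbf a$ and $\mathbf a'$ at every position of $Q$. Both arrays are supported on strings with exactly $m$ inner symbols, so all remaining symbols are outer. The first row of the table then forces them to spell $I$ and $J$. The surviving terms have coefficient one and form the required inner product.

**Preprocessing.** The *weight* of a pattern is its number of zeros and stars. Call a pattern *ordered* if no zero comes after a star. For each tile, store $P(\pi)$ for all ordered patterns of weight at most $m-t$.

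A pattern without stars needs one multiplication. Any other satisfies
$$P(\pi)=\sum_{\gamma\in\Gamma}P(\pi\text{ with its first star replaced by }\gamma). \tag{4}$$
The patterns on the right are ordered, have no greater weight, and have fewer stars. The table can therefore be filled in time $m^{O(1)}$ per pattern.

There are $(j+1)\binom Lj9^{L-j}$ ordered patterns of weight $j$. For $1\le j\le m$, lowering $j$ by one multiplies $\binom Lj9^{L-j}$ by $9j/(L-j+1)\le9/(\Lambda-1)$. The table thus has at most
$$(m+1)^2\Big(\frac9{\Lambda-1}\Big)^t\binom Lm9^{L-m}\le(m+1)^2\,5^{-m}\binom Lm9^{L-m}$$
entries. Comparing with the size of a tile, the total time is $n^2m^{O(1)}5^{-m}=O(n^2/g^C)$.

**Queries.** The pattern of an entry is ordered and has weight $m$. Expand it by (4) until the weight drops to $m-t$ or no star remains. In the first case, read the table. In the second, multiply two stored numbers.

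A leaf of this expansion is determined by the at most $t$ positions of $Q$ that received nonzero symbols, together with those symbols. The query time is therefore
$$m^{O(1)}\sum_{j\le t}\binom mj9^j=O(2^{m/C})=O(\sqrt g). \qquad∎$$

### Labels from a random sample

The second tool is a form of the sampling technique of Clarkson [10] and Meiser [15]. We need its cells to have names that can be reused on different inputs.

Fix a semialgebraic set $\Psi$ of pairs $(\xi,\zeta)$, defined by the signs of polynomials $f_1,\dots,f_p$. Let $\zeta^*\in\mathbb R^e$, with $e\ge2$, list all monomials in $\zeta$ up to a sufficiently large degree, including the monomial $1$. We can then write
$$f_\nu(\xi,\zeta)=\langle h_\nu(\xi),\zeta^*\rangle$$
for polynomial maps $h_1,\dots,h_p$.

Let $\xi_1,\dots,\xi_n$ be given, and let $S\subseteq[n]$.

- A *symbol over $S$* is either a pair $(l,\nu)\in S\times[p]$, standing for the vector $h_\nu(\xi_l)$, or the name of one of the $e$ unit vectors.
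- A *generator* is a sign together with a list of $e-1$ symbols. It stands for that sign times the cross product of the $e-1$ vectors, that is, their vector of signed maximal minors.
- A *label* is a nonempty list of at most $e$ generators.

The set of labels depends only on $S$ and $\Psi$. The vectors $r_1,\dots,r_{e'}$ that a label stands for are polynomials in a constant number of the $\xi_l$.

An index $l\in[n]$ is *open* for the label if some form $\langle h_\nu(\xi_l),\cdot\rangle$ takes both a positive and a negative value on $r_1,\dots,r_{e'}$. Otherwise, each of these $p$ forms has constant sign on the combinations of $r_1,\dots,r_{e'}$ with strictly positive coefficients. In that case, we call $l$ *accepted* if those $p$ signs satisfy the formula defining $\Psi$.

A label *fits* $\zeta$ if no index of $S$ is open, the vectors $r_1,\dots,r_{e'}$ are linearly independent, and $\zeta^*$ is a strictly positive combination of them. For a fitting label and an index $l$ that is not open, $l$ is accepted if and only if $(\xi_l,\zeta)\in\Psi$.

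**Lemma 5.** *There is an integer $c_0=c_0(\Psi)$ such that, if $S$ consists of $s$ independent uniform samples from $[n]$, then:*

1. *there are $O(s^{c_0})$ labels over $S$;*
2. *every $\zeta$ has a fitting label, which can be found in time $O(s^{c_0})$;*
3. *the largest number of open indices of any fitting label has expectation $O((n/s)\log n)$.*

*Proof.* A label consists of a constant number of symbols, which gives the first claim.

For the second, take each vector $h$ named by a symbol. Impose the constraint $\langle h,\cdot\rangle\ge0$ if $\langle h,\zeta^*\rangle\ge0$, and $\langle h,\cdot\rangle\le0$ otherwise. The resulting polyhedral cone contains $\zeta^*\neq0$. It lies in an orthant, so it is pointed. By Carathéodory's theorem, $\zeta^*$ is a strictly positive combination of linearly independent extreme rays. Each extreme ray makes $e-1$ linearly independent constraints tight, so it is spanned by a generator. No form coming from $S$ takes both signs on the cone. These generators therefore form a fitting label, and we find one by trying all labels.

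For the third claim, there are $n^{O(1)}$ labels over $[n]$, and the open indices of each do not depend on $S$. If a label has more than $B(n/s)\ln n$ open indices, then $S$ misses all of them with probability at most $n^{-B}$. For a large constant $B$, the probability that this happens for any label is at most $1/n$. ∎

### Sums of semialgebraic matrices

We now combine the two tools. The decomposition into a low-rank part and a sparse part is in the spirit of Chan's algorithm for geometrically weighted graphs [7].

**Lemma 6.** *For every semialgebraic set $\Psi$ and integer $C\ge1$ there is $\varepsilon>0$ with the following property. Let $2\le g\le n^\varepsilon$ be an integer. Suppose we are given points $\zeta_{l,i}$ and $\xi_{l,j}$, for $i,j\in[n]$ and at most $g$ values of $l$. After preprocessing in expected time $\tilde O(n^2/g^C)$, we can return*
$$\#\{l:(\xi_{l,j},\zeta_{l,i})\in\Psi\}$$
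*for any pair $(i,j)$ in time $\tilde O(\sqrt g)$.*

*Proof.* For each $l$, apply Lemma 5 to $\xi_{l,1},\dots,\xi_{l,n}$ with $s=g^{C+1}$. For every label, list its open and its accepted indices $j$. For every $i$, find a label $\sigma(l,i)$ that fits $\zeta_{l,i}$. Define
$$X[i,(l,\sigma)]=\chi\big(\sigma=\sigma(l,i)\big),\qquad Y[(l,\sigma),j]=\chi\big(j\text{ is accepted by }\sigma\text{ in instance }l\big).$$
All this takes time $ng^{O(1)}$, which is within the bound for small $\varepsilon$. The inner dimension is at most $g^{C'}$ for a constant $C'\ge C$. Preprocess $X$ and $Y$ by Lemma 4 with parameter $C'$.

Next, for every $l$ and $i$, test the open indices $j$ of $\sigma(l,i)$ directly, and record $(i,j)$ whenever $(\xi_{l,j},\zeta_{l,i})\in\Psi$. By Lemma 5, the expected number of tests is
$$O\big(gn\cdot(n/s)\log n\big)=\tilde O(n^2/g^C).$$
Sort the records. The answer for $(i,j)$ is $(XY)[i,j]$ plus the number of times that $(i,j)$ was recorded. ∎

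### The counting algorithm

*Proof of Theorem 3.* View $\Phi$ as a set of pairs $(\xi,\zeta)$, where $\xi$ consists of the first two weights and $\zeta$ is the third. Let $c_0=c_0(\Phi)$. Put $g=\lfloor n^\varepsilon\rfloor$ for a small constant $\varepsilon$ chosen below. Draw one sample $S$ of $g^2$ indices from $[n]$, and split $[n]$ into $\lceil n/g\rceil$ intervals of at most $g$ indices.

For each pair $(i,j)$, we apply Lemma 5 to
$$\xi_l=(u_{il},v_{lj})\quad(l\in[n]),\qquad\zeta=z_{ij}.$$
All pairs share the same $O(g^{2c_0})$ labels, although the vectors that a label stands for depend on the pair.

Fix a label $\sigma$. Whether $l$ is open for $\sigma$ at the pair $(i,j)$, and whether it is accepted, are decided by signs of polynomials in two points of constant dimension. The first point consists of $u_{il}$ and the vectors $u_{il'}$ for the indices $l'$ occurring in $\sigma$. The second consists of $v_{lj}$ and the corresponding vectors $v_{l'j}$. Thus the first depends only on $(l,i)$, the second only on $(l,j)$, and *neither involves $z_{ij}$*.

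The polynomials depend only on the shape of $\sigma$, that is, on $\sigma$ with its sample indices erased. So only finitely many semialgebraic sets arise, and they are determined by $\Phi$. Choose $\varepsilon\le1/(2c_0+1)$ small enough that Lemma 6 applies to all of them with $C=2c_0$. The algorithm is as follows.

1. For each label and each interval, build two structures from Lemma 6. One counts the open indices of the interval, and the other counts its accepted indices.
2. For each pair $(i,j)$:
   - (a) Find a label $\sigma$ that fits $z_{ij}$.
   - (b) For each interval, query both structures for $\sigma$ at $(i,j)$. If the interval has no open index, add its number of accepted indices to the count for $(i,j)$.
   - (c) For each remaining interval, test its indices directly and add the number of successes.

The counts are correct for every choice of $S$, because a fitting label classifies correctly all indices that are not open.

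Step 1 takes expected time
$$\tilde O\big(g^{2c_0}\cdot(n/g)\cdot n^2/g^{2c_0}\big)=\tilde O(n^3/g).$$
Over all pairs, step 2(a) takes time $O(n^2g^{2c_0})=O(n^3/g)$, and step 2(b) takes time $\tilde O(n^2\cdot(n/g)\sqrt g)$. By Lemma 5, a pair has $O((n/g^2)\log n)$ open indices in expectation. Each causes at most $g$ direct tests, so step 2(c) takes expected time $\tilde O(n^3/g)$.

The total is $\tilde O(n^3/\sqrt g)$, and we can take $\delta=\varepsilon/3$. ∎

## 4 An exact algorithm for semialgebraic subset selection

We can now prove the main theorem.

**Theorem 4.** *For every constant $k\ge3$ and every semialgebraic function $F$, there is $\delta>0$ such that Problem 3 can be solved in expected time $O(n^{k-\delta})$.*

*Proof.* By the Tarski–Seidenberg theorem, the condition $F(w_T)<F(w_{T_0})$ is a fixed Boolean combination of polynomial inequalities in $w_T$ and $w_{T_0}$. In particular, it can be tested in constant time. By Lemma 2, it suffices to decide whether some $T$ satisfies it for a given $T_0$.

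Enumerate the set $U$ of the $k-3$ smallest elements of $T$, and call the other elements $i<l<j$. Let $u_{il}$ list the indices in $U\cup\{i,l\}$ and the entries of $w$ between them. Define $v_{lj}$ and $z_{ij}$ in the same way, and append $w_{T_0}$ to $z_{ij}$.

These vectors have constant dimension, and every entry of $w_T$ occurs in one of them. The ordering of the indices and the inequality $F(w_T)<F(w_{T_0})$ therefore define one fixed semialgebraic set $\Phi$. Theorem 3 handles each $U$ in expected time $O(n^{3-\delta})$, and there are $O(n^{k-3})$ choices of $U$. ∎

Together with Lemma 1, this gives the remaining results of Table 1.

**Corollary 1.** *For every constant $k\ge3$, the nearest induced simplex problem and each of the other problems in Lemma 1 can be solved exactly in expected time $O(n^{k-\delta}+dn^2)$, with $\delta>0$ independent of $d$.*

The algorithm of Theorem 4 examines its input only through signs of polynomials of constant degree. When $F$ is defined over the rationals and the input consists of $O(\log n)$-bit integers, the same bound therefore holds on the word RAM.

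## 5 Discussion

Exhaustive search is not optimal for exact sparse regression in any dimension, nor for any other fixed semialgebraic objective on the pairwise data of at least three items. The savings are small and the hidden constants are large, so the algorithms are of theoretical interest only.

In Theorem 1 the saving is an absolute constant, while in Theorems 3 and 4 it depends on the objective. Some such dependence is to be expected. Problem 4 contains many independent instances of Hopcroft's problem in dimension $c$, and that problem needs nearly quadratic time in superconstant dimension under the Orthogonal Vectors hypothesis [18].

Our saving does not grow with $k$. The question of Gupte and Vaikuntanathan [12], whether time $n^{(1-\varepsilon)k}$ is achievable, is not answered here. Nor do we reach the exponent $k-1$ of the approximation algorithms in [4]. By the reduction in [13], going polynomially below $n^{k-1}$ on the real RAM would also give a faster algorithm for affine degeneracy testing in that model.
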